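\documentclass[a4paper,leqno,11pt]{amsart}

\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Ran}{\mathsf{R}}
\newcommand{\Haj}{\mathsf{M}^{1,2}(\mu)}
\newcommand{\test}{\mathcal{C}_c^{\infty}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\renewcommand*\d{\mathop{}\!\mathrm{d}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
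\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[The square root problem in non-divergence form]{The Kato square root problem for non-divergence form elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the domain of the square root of a uniformly elliptic operator $L=-a_{ij}\partial_i\partial_j$ on $\R^n$, $n\geq2$, in the space $L^2(\mu)$ of its invariant measure. The domain is the Haj{\l}asz--Sobolev space of $\mu$, with constants that depend only on dimension and ellipticity. In particular, the Riesz transform $\nabla L^{-1/2}$ is always bounded. The classical estimate $\|\sqrt Lu\|\eqsim\|\nabla u\|$ was known when the density of $\mu$ is an $A_2$ weight. We prove it for $L$ and its adjoint whenever $\mu$ supports a Poincar\'e inequality, and we show that it is false in general, in every dimension $n\geq2$. The positive results come from a new regularity property: gradients of solutions have a fractional derivative in $L^2(\mu)$. We also treat Schr\"odinger operators $L+V$ with reverse H\"older potentials, and we obtain non-tangential estimates for the Regularity and Neumann problems with square integrable data.
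\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

The solution of Kato's conjecture by Auscher--Hofmann--Lacey--McIntosh--Tchamitchian in~\cite{AHLMT} identifies the domain of the square root of a divergence form elliptic operator with its energy space. Since the square root is the Dirichlet-to-Neumann map of a block equation in a half-space, this is also the basic estimate for boundary value problems with square integrable data. Much subsequent work asks how far the identification survives when the operator has singular terms. Morris--Turner showed in~\cite{MT} that it persists for Schr\"odinger operators with reverse H\"older potentials, once the Sobolev space has been adapted to the potential. We consider the same question for the other classical family of elliptic operators with rough coefficients, namely those in non-divergence form. Here the square root domain can always be identified, but the energy space is in general the wrong answer.

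Throughout, $n\geq2$ and
\begin{equation}\label{eq:L}
Lu\coloneqq-\sum\nolimits_{i,j=1}^na_{ij}\partial_i\partial_ju,
\qquad
\lambda|\xi|^2\leq A(x)\xi\cdot\xi\leq\Lambda|\xi|^2\quad(x,\xi\in\R^n),
\end{equation}
where $A=(a_{ij})$ is real and symmetric and $0<\lambda\leq\Lambda<\infty$. Equations with merely measurable coefficients need not have unique solutions, as Nadirashvili showed in~\cite{Nad}. As is customary, we therefore assume qualitatively that $A$ is smooth with bounded derivatives, and seek estimates whose constants are \textit{structural}, meaning that they depend only on $n$, $\lambda$ and $\Lambda$.

There is a positive solution $W$ of the adjoint equation $\sum\partial_i\partial_j(a_{ij}W)=0$ in $\R^n$, unique up to a constant factor. The measure $\d\mu\coloneqq W\d x$ is invariant for the heat semigroup, and $L$ is maximal accretive in $L^2(\mu)$ with
\begin{equation}\label{eq:energy}
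\langle Lu,u\rangle=\int_{\R^n}A\nabla u\cdot\nabla u\d\mu
\end{equation}
for all real $u\in\test(\R^n)$. Here and below, $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and the adjoint $L^*$ refer to $L^2(\mu)$. The square root problem for $L$ asks whether
\begin{equation}\label{eq:Kato}
\|\sqrt Lu\|\eqsim\|\nabla u\|\eqsim\|\sqrt{L^*}u\|
\end{equation}
for all $u\in\test(\R^n)$.

The closest earlier work is that of Escauriaza--Hidalgo-Palencia--Hofmann in~\cite{EHH}. They obtained the square root estimates under the additional hypothesis that $W$ belongs to the Muckenhoupt class $A_2$, which holds when the coefficients have small BMO norm. In general $W$ is only an $A_\infty$ weight, by the results of Bauman in~\cite{Bau} and Fabes--Stroock in~\cite{FS}. For example, every weight $(1+|x|^2)^{\alpha}$ with $\alpha>0$ occurs. To our knowledge, neither inequality between $\|\sqrt Lu\|$ and $\|\nabla u\|$ was previously decided for general coefficients.

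On the divergence form side, the estimate is known for $A_2$-degenerate operators by Cruz-Uribe--Rios~\cite{CR}, and for coefficients with antisymmetric part in BMO by Escauriaza--Hofmann~\cite{EH}. Potentials are treated by Bailey~\cite{Bai}, Morris--Turner~\cite{MT} and Dumont--Morris~\cite{DM}. Recent developments include Robin boundary conditions, by Bechtel--Ros\'en~\cite{BR}, and kinetic operators, by Nystr\"om~\cite{Nys}. Each of these results starts from a sesquilinear form that is bounded on the space to be identified. We can write
\[
L=-W^{-1}\div(WA\nabla)+W^{-1}\div(WA)\cdot\nabla,
\]
but the drift is scale-critical and not small, and we will see that the form $\langle Lu,v\rangle$ can be unbounded with respect to the energy norm.

Our approach does not use a $T(b)$ argument. We prove instead that gradients of solutions have $\delta>0$ derivatives in $L^2(\mu)$, where $\delta$ is structural (see Proposition~\ref{prop:decay}). The proof combines three facts. Affine functions are solutions, so Caccioppoli's inequality bounds the oscillation of $\nabla u$ by the distance from $u$ to affine functions. An Aleksandrov-type contact argument shows that a fixed proportion of this oscillation becomes visible within boundedly many dyadic generations. Finally, the contributions of different generations are orthogonal in $L^2(\mu)$. Contact arguments of this kind underlie the $W^{2,\varepsilon}$ estimate of Lin in~\cite{Lin} (see also~\cite{CC}), and we use the sliding method of Savin in~\cite{Sav}.

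The gain in regularity identifies the domain of $L^{s/2}$ for all $s\in(0,1+\delta)$ in terms of affine approximation (see Theorem~\ref{thm:powers}), so the square root is no longer an endpoint. The principle of reaching the square root from higher fractional powers goes back to McIntosh and is used by Egert--Haller-Dintelmann--Tolksdorf in~\cite{EHT}. We then prove an $A_\infty$-weighted version of the theorem of Dorronsoro in~\cite{Dor} to recognise the space obtained when $s=1$.

To state the results, define the sharp maximal function of $u\in L^1_{\mathrm{loc}}(\mu)$ by
\[
u^\sharp(x)\coloneqq\sup_{B\ni x}\frac1{r(B)}\fint_B|u-u_B|\d\mu,\qquad u_B\coloneqq\fint_Bu\d\mu,
\]
where $B$ ranges over balls and $r(B)$ is the radius. The \textit{Haj{\l}asz--Sobolev space} is
\[
\Haj\coloneqq\{u\in L^2(\mu):u^\sharp\in L^2(\mu)\}.
\]
We say that $\mu$ \textit{supports a Poincar\'e inequality} if there is $C_P<\infty$ such that
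\begin{equation}\label{eq:PI}
\fint_B|u-u_B|\d\mu\leq C_P\,r(B)\Big(\fint_{2B}|\nabla u|^2\d\mu\Big)^{1/2}
\end{equation}
for all balls $B$ and Lipschitz functions $u$. This holds when $W\in A_2$ (see~\cite{FKS}). Our main result is the following.

\begin{thm}\label{thm:main}
If $L$ satisfies \eqref{eq:L}, then the following properties hold:
\begin{enumerate}
\item $\D(\sqrt L)=\Haj$ and $\|\sqrt Lu\|\eqsim\|u^\sharp\|$ for all $u\in\Haj$;
\item $\D(\sqrt L)\subseteq\D(\sqrt{L^*})$ and $\|\nabla u\|+\|\sqrt{L^*}u\|\lesssim\|\sqrt Lu\|$ for all $u\in\D(\sqrt L)$;
\item If $\mu$ supports a Poincar\'e inequality, then \eqref{eq:Kato} holds for all $u\in\test(\R^n)$.
\end{enumerate}
The constants are structural, except that in (3) they also depend on $C_P$.
\end{thm}

The maximal function in (1) cannot be replaced by the gradient, so the square root problem in the form \eqref{eq:Kato} has a negative answer.

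\begin{thm}\label{thm:counter}
For each $n\geq2$, there exist smooth coefficients with bounded derivatives satisfying \eqref{eq:L} with $\lambda=\frac1{30}$ and $\Lambda=30$, and functions $u_k\in\test(\R^n)$, such that
\[
\frac{\|\sqrt Lu_k\|}{\|\nabla u_k\|}\to\infty
\quad\text{ and }\quad
\frac{\|\sqrt{L^*}u_k\|}{\|\nabla u_k\|}\to\infty .
\]
For this operator, $\mu$ does not support a Poincar\'e inequality, and the numerical range of $L$ is not contained in any sector $|\arg z|\leq\omega$ with $\omega<\frac\pi2$.
\end{thm}

The next result is the non-divergence counterpart of the square root estimate for Schr\"odinger operators in~\cite{MT}. We write $V\in B^2(\mu)$ with constant $\upsilon$ when $V\geq0$ is locally square integrable and $(\fint_QV^2\d\mu)^{1/2}\leq\upsilon\fint_QV\d\mu$ for all cubes $Q$. By \eqref{eq:avg} below, this class contains the unweighted reverse H\"older class $B^{2n}(\R^n)$, and hence all non-negative polynomials.

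\begin{thm}\label{thm:pot}
If $L$ satisfies \eqref{eq:L} and $V\in B^2(\mu)$ with constant $\upsilon$, then $H\coloneqq L+V$ is maximal accretive on $\D(L)\cap\D(V)$, and
\[
\D(\sqrt H)=\Haj\cap\D(V^{1/2})\quad\text{ with }\quad\|\sqrt Hu\|\eqsim\|u^\sharp\|+\|V^{1/2}u\|,
\]
where the constants depend only on $n$, $\lambda$, $\Lambda$ and $\upsilon$.
\end{thm}

We also obtain estimates for the block equation $\partial_t^2U+\sum a_{ij}(x)\partial_i\partial_jU=0$ in the half-space $\R^{n+1}_+$. These use the non-tangential maximal function
\[
N_*F(x)\coloneqq\sup_{t>0}\Big(\fint_t^{2t}\fint_{B(x,t)}|F|^2\d\mu\d s\Big)^{1/2}.
\]

\begin{thm}\label{thm:bvp}
If $L$ satisfies \eqref{eq:L}, then the following properties hold with structural constants:
\begin{enumerate}
\item For each $f\in\Haj$, the solution $U(t)\coloneqq e^{-t\sqrt L}f$ converges to $f$ in $L^2(\mu)$ as $t\to0^+$, and $\|N_*(\nabla_{t,x}U)\|\eqsim\|f^\sharp\|$;
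\item For each $h\in L^2(\mu)$, there is a solution $U$ such that $\partial_tU(t)\to h$ in $L^2(\mu)$ as $t\to0^+$, and $\|N_*(\nabla_{t,x}U)\|\eqsim\|h\|$.
\end{enumerate}
\end{thm}

By Theorem~\ref{thm:counter}, the norm $\|f^\sharp\|$ in (1) cannot be replaced by $\|\nabla f\|$. One question is left open: we do not know whether the inclusion $\D(\sqrt L)\subseteq\D(\sqrt{L^*})$ is always an equality.

Section~\ref{sec:pre} records the known facts that we use. The regularity theorem and the domains of fractional powers are in Section~\ref{sec:reg}, and the comparison with $\Haj$ is in Section~\ref{sec:sob}. Section~\ref{sec:pot} contains the maximal inequality for potentials, and Section~\ref{sec:ex} contains the construction behind Theorem~\ref{thm:counter}. The four theorems are proved in Section~\ref{sec:con}.

The symbols $\lesssim$ and $\eqsim$ denote inequalities with structural constants, unless stated otherwise. The dyadic cubes of side-length $\ell(Q)=2^{-k}$ form $\Delta_k$, and $\Delta\coloneqq\bigcup_k\Delta_k$. Concentric dilates are written $\kappa Q$ and $\kappa B$, and $B_r\coloneqq B(0,r)$. The Hardy--Littlewood maximal operators for Lebesgue measure and for $\mu$ are $\cM$ and $\cM_\mu$. An infimum $\inf_p$ is always over affine functions $p$. Since $L$ is real, it suffices to prove our estimates for real-valued functions.

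\section{Preliminaries}\label{sec:pre}

We collect here the properties of the invariant measure and the heat semigroup. All structural estimates are preserved when $A(x)$ and $W(x)$ are replaced by $A(x_0+rx)$ and $W(x_0+rx)$, and we rescale in this way without further comment.

\subsection{The Adjoint Solution}

The following result is due to Escauriaza in \cite[Theorems 1.1 and 1.2]{Esc}, building on \cite{Bau,FS}.

\begin{prop}\label{prop:Esc}
The equation $\sum\partial_i\partial_j(a_{ij}W)=0$ has a positive smooth solution in $\R^n$, unique up to a constant factor, and $(\fint_BW^{n/(n-1)}\d x)^{(n-1)/n}\lesssim\fint_BW\d x$ for all balls $B$. The fundamental solution of $\partial_\tau+L$ has the form $K_\tau(x,y)W(y)$, where
\[
0\leq K_\tau(x,y)\lesssim\mu(B(x,\sqrt\tau))^{-1}e^{-c|x-y|^2/\tau}
\]
for a structural $c>0$.
\end{prop}

Thus $W\in A_\infty$ and $\mu$ is doubling. There is a structural $\theta>0$ such that
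\begin{equation}\label{eq:avg}
\Big(\fint_B|f|^\theta\d x\Big)^{1/\theta}\lesssim\fint_B|f|\d\mu\lesssim\Big(\fint_B|f|^n\d x\Big)^{1/n}
\end{equation}
for all balls and cubes $B$. In particular, $(|E|/|B|)^{1/\theta}\lesssim\mu(E)/\mu(B)\lesssim(|E|/|B|)^{1/n}$ when $E\subseteq B$. Doubling also gives
\begin{equation}\label{eq:aff}
\sup_{\kappa B}|p|\lesssim\kappa\fint_B|p|\d\mu
\quad\text{ and }\quad
\int_{\R^n}\fint_{B(x,r)}|f|\d\mu\d\mu(x)\eqsim\int_{\R^n}|f|\d\mu
\end{equation}
for affine $p$, $\kappa\geq1$ and $r>0$.

The adjoint equation states that $\int L\varphi\d\mu=0$ for all $\varphi\in\mathcal C^2_c(\R^n)$. We use this together with the product rule
\begin{equation}\label{eq:product}
L(uv)=uLv+vLu-2A\nabla u\cdot\nabla v .
\end{equation}
Taking $\varphi=u^2$ gives \eqref{eq:energy}. Taking $\varphi=\eta^2u^2$, for a cut-off $\eta$, gives Caccioppoli's inequality
\begin{equation}\label{eq:Cacc}
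\fint_B|\nabla u|^2\d\mu\lesssim r(B)^{-2}\fint_{2B}|u|^2\d\mu+r(B)^2\fint_{2B}|Lu|^2\d\mu .
\end{equation}

We also need the Krylov--Safonov H\"older and Harnack inequalities with bounded right-hand side, and the local maximum principle (see \cite[Sections 9.7--9.8]{GT}). By \eqref{eq:avg}, the last of these gives
\begin{equation}\label{eq:lmp}
\sup_Bw\lesssim_p\Big(\fint_{2B}|w|^p\d\mu\Big)^{1/p}
\end{equation}
for all $p>0$, whenever $w\in W^{2,n}(2B)$ and $Lw\leq0$ in $2B$.

\subsection{The Heat Semigroup and Quadratic Estimates}

For fixed $y$, the function $k(\tau,x)\coloneqq K_\tau(x,y)$ solves $\partial_\tau k+Lk=0$, and so do its difference quotients in $\tau$. Finitely many applications of the parabolic Krylov--Safonov estimate to these quotients, as in \cite[Section 5.3]{CC}, give
\begin{equation}\label{eq:Gauss}
|\tau^j\partial_\tau^jK_\tau(x,y)|\lesssim\mu(B(x,\sqrt\tau))^{-1}e^{-c|x-y|^2/\tau},\qquad j\in\{0,1,2\}.
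\end{equation}
Uniqueness for the Cauchy problem with polynomial growth shows that $\int K_\tau(x,y)p(y)\d\mu(y)=p(x)$ for affine $p$. We also have $\int K_\tau(x,y)\d\mu(x)=1$. Indeed, $\int L(\eta k)\d\mu=0$ for every cut-off $\eta$, so letting $\eta\to1$ and using \eqref{eq:product}, \eqref{eq:Cacc} and \eqref{eq:Gauss} shows that this integral does not depend on $\tau$.

These kernels therefore define a contraction semigroup $e^{-\tau L}$ on $L^2(\mu)$. It is bounded analytic by \eqref{eq:Gauss}, and it tends strongly to zero as $\tau\to\infty$. Hence $L$ is injective, maximal accretive, and sectorial of a structural angle less than $\frac\pi2$. Cutting off the smooth functions $e^{-\tau L}f$ and using \eqref{eq:Cacc} shows that $\test(\R^n)$ is a core for $L$, and hence for $\sqrt L$. Note also that $\test(\R^n)\subseteq\D(L^*)$.

Set $\Theta_t\coloneqq t^2Le^{-t^2L}$. McIntosh's theory (see \cite{Mc} and \cite[Chapters 5--7]{Haa}) gives the reproducing formula $u=8\int_0^\infty\Theta_t^2u\frac{\d t}t$ and the quadratic estimates
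\begin{equation}\label{eq:QE}
\|L^{s/2}u\|^2\eqsim_s\int_0^\infty t^{-2s}\|\Theta_tu\|^2\frac{\d t}t,\qquad0<s<2.
\end{equation}
For $u\in L^2(\mu)$, the right-hand side is finite precisely when $u\in\D(L^{s/2})$.

\section{Regularity beyond the First Derivative}\label{sec:reg}

The purpose of this section is to characterise the fractional powers of $L$ using the quantities
\[
\omega(u,r)^2\coloneqq\int_{\R^n}\inf_p\fint_{B(x,r)}|u-p|^2\d\mu\d\mu(x)
\quad\text{ and }\quad
[u]_s^2\coloneqq\int_0^\infty r^{-2s}\omega(u,r)^2\frac{\d r}r .
\]
Each $\omega(\cdot,r)$ is a seminorm on $L^2(\mu)$, and $\omega(u,r)\lesssim\|u\|$ by \eqref{eq:aff}.

\begin{thm}\label{thm:powers}
There is a structural $\delta\in(0,1)$ such that, whenever $0<s<1+\delta$, we have $\D(L^{s/2})=\{u\in L^2(\mu):[u]_s<\infty\}$ and $\|L^{s/2}u\|\eqsim_s[u]_s$.
\end{thm}

\subsection{Contact Sets}

We begin by showing that the oscillation of a solution is detected by the $\mu$-averages of its gradient at a fixed smaller scale.

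\begin{lem}\label{lem:contact}
There are structural constants $c>0$ and $m\in\N$ with the following property. If $v\in\mathcal C^2(\overline{B_4})$ satisfies
\[
\osc_{B_1}v=1,\qquad\osc_{B_4}v\leq44\quad\text{ and }\quad|Lv|\leq1,
\]
then there is a compact set $G\subset B_4$ with $\mu(G)\geq c\mu(B_4)$ such that $|\fint_P\nabla v\d\mu|\geq c$ for every cube $P$ of side-length $2^{-m}$ that meets $G$.
\end{lem}

\begin{proof}
Choose $x_0,x_1\in\overline{B_1}$ with $v(x_1)-v(x_0)=1$. The H\"older estimate provides a structural $\rho\in(0,\frac1{10}]$ such that $v\geq v(x_0)+\frac12$ on $B(x_1,2\rho)$. The function
\[
\Phi(x)\coloneqq\tfrac1{40}|x|^2+\tfrac18(\tfrac{10}{21}|x|)^{40}
\]
is smooth and uniformly convex. It satisfies $\Phi\leq\frac14$ when $|x|\leq2.1$, and $\Phi\geq45$ when $|x|\geq2.5$. Let $G$ be the compact set of points that minimise $v+\Phi(\cdot-y)$ over $\overline{B_4}$ for some $y\in\overline{B(x_1,\rho)}$.

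Let $x\in G$ correspond to $y$. Comparison with $x_0$ shows that the minimum is at most $v(x_0)+\frac14$. Thus $|x-y|<2.5$ and $x\notin B(x_1,2\rho)$, so $|x|<3.6$ and $|x-y|\geq\rho$. At this interior minimum,
\[
\nabla v(x)=-\nabla\Phi(x-y)\quad\text{ and }\quad D^2v(x)\geq-CI .
\]
It follows that $|\nabla v(x)|\geq\rho/20$. Since $|Lv|\leq1$, ellipticity also gives $|D^2v(x)|\lesssim1$. The $\mathcal C^1$ map $T(x)\coloneqq x-(\nabla\Phi)^{-1}(-\nabla v(x))$ therefore has bounded derivative on $G$, and $T(G)\supseteq B(x_1,\rho)$. The area formula gives $|G|\gtrsim1$, so $\mu(G)\gtrsim\mu(B_4)$ by \eqref{eq:avg}.

Now let $p$ be the first-order Taylor polynomial of $v$ at $x\in G$. Minimality implies that $v\geq p-C|\cdot-x|^2$ on $B_4$. For $s\leq\frac15$, the function $v-p+4Cs^2$ is thus non-negative on $B(x,2s)$ and equals $4Cs^2$ at $x$. Since $Lp=0$, Harnack's inequality gives $|v-p|\lesssim s^2$ on $B(x,s)$. Applying \eqref{eq:Cacc} to $v-p$, and using doubling, we obtain
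\[
\fint_P|\nabla v-\nabla v(x)|^2\d\mu\lesssim\ell(P)^2
\]
for every sufficiently small cube $P$ containing $x$. The result follows by choosing $m$ large.
\end{proof}

\subsection{Decay of the Affine Excess}

For continuous $u$, define the \textit{affine excess}
\[
E(x,r)\coloneqq r^{-1}\inf_p\sup_{B(x,r)}|u-p| .
\]
The following estimate is the main step in the paper.

\begin{prop}\label{prop:decay}
There is a structural $\delta\in(0,1)$ such that
\[
\int_{\R^n}E(x,r)^2\d\mu(x)\lesssim r^{2\delta}\int_{\R^n}\sup_{B(x,1)}(|u|+|Lu|)^2\d\mu(x)
\]
for all $u\in\mathcal C^2(\R^n)$ and $r\in(0,1]$.
\end{prop}

\begin{proof}
Let $\mathcal N^2$ denote the integral on the right, which we may assume is finite, and set $F(x)\coloneqq\sup_{B(x,1)}|Lu|$. For $z\in\{0,\frac13\}^n$, let $\EE_k^z$ be the conditional expectation with respect to $\mu$ and the translated cubes $\Delta_k+z$. For $k\geq0$, define
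\[
h_k\coloneqq\int_{\R^n}E(x,2^{-k})^2\d\mu(x)
\quad\text{ and }\quad
e_k\coloneqq\sum\nolimits_z\|\nabla u-\EE_k^z\nabla u\|^2 .
\]
Note that $h_k\leq4^k\mathcal N^2$.

\textit{Step 1.} Fix an integer $j_0$ with $2^{j_0-1}>\sqrt n$. If $k\geq j_0$ and $x\in Q\in\Delta_k+z$, then $Q\subset B(x,2^{j_0-k-1})$. Applying \eqref{eq:Cacc} to $u-p$ on this ball gives
\[
\fint_Q|\nabla u-\EE_k^z\nabla u|^2\d\mu\lesssim E(x,2^{j_0-k})^2+4^{-k}F(x)^2 .
\]
Integrating in $x$, we obtain
\begin{equation}\label{eq:step1}
e_k\lesssim h_{k-j_0}+4^{-k}\mathcal N^2,\qquad k\geq j_0 .
\end{equation}

\textit{Step 2.} Let $k\geq5$ and $r=2^{-k}$, and take $m$ from Lemma~\ref{lem:contact}. We claim that
\begin{equation}\label{eq:step2}
E(x,r)^2\leq\tfrac14E(x,4r)^2+r^2F(x)^2+C\sum\nolimits_z\fint_{B(x,4r)}|\EE^z_{k+m}\nabla u-\EE^z_{k-5}\nabla u|^2\d\mu
\end{equation}
for all $x\in\R^n$. We may assume that $E(x,4r)<2E(x,r)$ and $rF(x)<E(x,r)$.

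Since $8r<2^{5-k}/3$, there is $z\in\{0,\frac13\}^n$ for which $B(x,4r)$ lies in a single cube of $\Delta_{k-5}+z$. Let $\xi$ be the value of $\EE_{k-5}^z\nabla u$ on that cube, and set
\[
\tilde u(y)\coloneqq u(y)-\xi\cdot y\quad\text{ and }\quad\gamma\coloneqq r^{-1}\osc_{B(x,r)}\tilde u\geq2E(x,r).
\]
On $B(x,4r)$, the function $\tilde u$ differs from an affine function by at most $4rE(x,4r)$. The oscillation of an affine function on a ball is proportional to the radius, so
\[
\osc_{B(x,4r)}\tilde u\leq4\osc_{B(x,r)}\tilde u+40rE(x,4r)\leq44r\gamma .
\]
Lemma~\ref{lem:contact} therefore applies to $v(y)\coloneqq\tilde u(x+ry)/(r\gamma)$ and the rescaled operator. It shows that $|\EE_{k+m}^z\nabla u-\xi|\geq c\gamma$ on a subset of $B(x,4r)$ whose $\mu$-measure is at least $c\mu(B(x,4r))$. This proves \eqref{eq:step2}.

\textit{Step 3.} Let $J\coloneqq j_0+5$. For $j\geq J$, orthogonality gives
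\[
\sum\nolimits_z\|\EE^z_{j+m}\nabla u-\EE^z_{j-5}\nabla u\|^2=e_{j-5}-e_{j+m},
\]
where all terms are finite by \eqref{eq:step1}. Integrating \eqref{eq:step2} and using \eqref{eq:aff}, we obtain
\[
h_j\leq\tfrac14h_{j-2}+4^{-j}\mathcal N^2+C(e_{j-5}-e_{j+m}).
\]
Now sum over $k\leq j\leq N$, where $k\geq J$. The sequence $(e_j)$ is non-increasing, so the last terms contribute at most $C(m+5)e_{k-5}$. Using \eqref{eq:step1} and letting $N\to\infty$, we find that the tails $T_k\coloneqq\sum_{j\geq k}h_j$ are finite and satisfy
\[
T_k\leq C_0\big(h_{k-1}+h_{k-2}+h_{k-J}+4^{-k}\mathcal N^2\big)\leq C_0\big(T_{k-J}-T_k+4^{-k}\mathcal N^2\big)
\]
for a structural $C_0$. Hence $T_0\lesssim\mathcal N^2$ and
\[
T_k\leq\tfrac{C_0}{1+C_0}T_{k-J}+4^{-k}\mathcal N^2 .
\]
Iteration gives $h_k\leq T_k\lesssim4^{-\delta k}\mathcal N^2$ for a structural $\delta\in(0,1)$. This completes the proof, since $E(x,r)\leq2E(x,2^{-k})$ when $2^{-k-1}<r\leq2^{-k}$.
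\end{proof}

Together with \eqref{eq:step1}, the proposition shows that $\|\nabla u-\EE^z_k\nabla u\|\lesssim2^{-\delta k}\mathcal N$ for $k\geq j_0$. This is the fractional differentiability of the gradient described in the introduction.

\subsection{Domains of Fractional Powers}

It remains to compare the two scales of seminorms.

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
We first show that
\begin{equation}\label{eq:Jackson}
\|\Theta_tu\|\lesssim\sum\nolimits_{j\geq0}2^{-3j}\omega(u,2^jt).
\end{equation}
Fix $x$. Let $p_j$ be the best affine approximation to $u$ in $L^2(\mu)$ on $B^j\coloneqq B(x,2^jt)$, and set $o_j(x)^2\coloneqq\fint_{B^j}|u-p_j|^2\d\mu$. Doubling gives $(\fint_{B^0}|p_j-p_0|^2\d\mu)^{1/2}\lesssim C^jo_j(x)$. By \eqref{eq:aff}, after increasing $C$, the same bound holds for $(\fint_{B^j}|u-p_0|^2\d\mu)^{1/2}$. The kernel of $\Theta_t$ annihilates $p_0$, so \eqref{eq:Gauss} gives
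\[
|\Theta_tu(x)|\lesssim\sum\nolimits_{j\geq0}e^{-c4^j}C^jo_j(x).
\]
This proves \eqref{eq:Jackson}. By \eqref{eq:QE} and Minkowski's inequality, it follows that $\|L^{s/2}u\|\lesssim_s[u]_s$ for $0<s<2$.

For the converse, let $g\in L^2(\mu)$. The function $\Theta_1g$ is smooth, and \eqref{eq:Gauss} shows that
\[
\sup_{B(x,1)}(|\Theta_1g|+|L\Theta_1g|)\lesssim\cM_\mu g(x).
\]
Proposition~\ref{prop:decay} therefore gives $\omega(\Theta_1g,r)\lesssim r^{1+\delta}\|g\|$ for $r\leq1$. By rescaling, and by the trivial bound when $r>t$, we have
\[
\omega(\Theta_tg,r)\lesssim\min\{1,(r/t)^{1+\delta}\}\|g\| .
\]
The reproducing formula now implies that
\[
r^{-s}\omega(u,r)\lesssim\int_0^\infty\min\{(t/r)^s,(r/t)^{1+\delta-s}\}\,t^{-s}\|\Theta_tu\|\frac{\d t}t .
\]
When $0<s<1+\delta$, Schur's test and \eqref{eq:QE} give $[u]_s\lesssim_s\|L^{s/2}u\|$, as required.
\end{proof}

\section{Sobolev Spaces adapted to the Invariant Measure}\label{sec:sob}

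In this section we identify the seminorm $[u]_1$ and prove that the form of $L$ is bounded with respect to it. Unweighted averages are not controlled in $L^2(\mu)$ when $W\notin A_2$, so all approximations to a general function $u$ are made with respect to $\mu$.

For $Q\in\Delta$, let $p_Q$ be the best affine approximation to $u$ in $L^2(5Q,\mu)$, and set
\[
\beta_u(Q)\coloneqq\ell(Q)^{-1}\Big(\fint_{5Q}|u-p_Q|^2\d\mu\Big)^{1/2}.
\]
Doubling shows that $[u]_1^2\eqsim\sum_{Q\in\Delta}\beta_u(Q)^2\mu(Q)$.

A \textit{Haj{\l}asz gradient} of $u$ is a function $g\geq0$ such that $|u(x)-u(y)|\leq|x-y|(g(x)+g(y))$ for all $x,y$ outside a null set. In that case $u^\sharp\lesssim\cM_\mu g$. Conversely, a structural multiple of $u^\sharp$ is always a Haj{\l}asz gradient (see \cite{Haj,HK}). Since $W$ is continuous and positive, each $u\in\Haj$ belongs to $W^{1,2}_{\mathrm{loc}}(\R^n)$, with
\begin{equation}\label{eq:gradsharp}
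|\nabla u|\lesssim u^\sharp\quad\text{almost everywhere.}
\end{equation}

\begin{prop}\label{prop:Dor}
If $u\in L^2(\mu)$, then $[u]_1\eqsim\|u^\sharp\|$.
\end{prop}

The two inequalities are proved in the next two subsections.

\subsection{Carleson Measure Estimate}

We start with Lipschitz functions.

\begin{lem}\label{lem:Lip}
If $v$ is $1$-Lipschitz and $R\in\Delta$, then $\sum_{Q\subseteq R}\beta_v(Q)^2\mu(Q)\lesssim\mu(R)$.
\end{lem}

\begin{proof}
Fix an even function $\varphi\in\test(B_1)$ with integral one. Write $\varphi_k\coloneqq2^{kn}\varphi(2^k\cdot)$ and $v^k\coloneqq\varphi_k*v$. For $Q\in\Delta_k$, define
\[
\alpha(Q)\coloneqq\sup_{5Q}\big(2^{-k}|D^2v^k|+2^k|v^{k+1}-v^k|\big).
\]
Both $2^{-k}D^2v^k$ and $2^k(v^{k+1}-v^k)$ have the form $\psi_k*\nabla v$, with $\psi\in\test$ of mean zero. Sobolev embedding on $5Q$ and Plancherel's theorem therefore give $\sum_{Q\subseteq R}\alpha(Q)^2|Q|\lesssim|R|$ for all $R\in\Delta$. The John--Nirenberg inequality for Carleson sequences improves this to
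\[
\fint_R\Big(\sum\nolimits_{Q\subseteq R}\alpha(Q)^2\one_Q\Big)^n\d x\lesssim1 .
\]
By \eqref{eq:avg}, it follows that $\sum_{Q\subseteq R}\alpha(Q)^2\mu(Q)\lesssim\mu(R)$.

For $Q\in\Delta_k$, write $v=v^k+\sum_{j\geq k}(v^{j+1}-v^j)$. Taylor's theorem for $v^k$ and the Cauchy--Schwarz inequality give
\[
\beta_v(Q)^2\mu(Q)\lesssim\sum_{j\geq k}2^{k-j}\sum_{Q'\in\Delta_j,\,Q'\subset5Q}\alpha(Q')^2\mu(Q').
\]
Summing over $Q\subseteq R$ completes the proof.
\end{proof}

\begin{proof}[Proof that {$[u]_1\lesssim\|u^\sharp\|$}]
Let $g\in L^2(\mu)$ be a Haj{\l}asz gradient of $u$. We set $g=\infty$ on the exceptional null set. By adding a positive continuous function of small norm, we may assume that $g$ is bounded below on bounded sets. For $i\in\Z$, let $E_i\coloneqq\{g\leq2^i\}$, which is non-empty because $\mu(\R^n)=\infty$. Let $r_i\coloneqq\dist(\cdot,E_i)$, and let $v_i$ be a $2^{i+1}$-Lipschitz extension of $u|_{E_i}$. Since $v_{j+1}=v_j$ on $E_j$, we have $|v_{j+1}-v_j|\leq2^{j+3}r_j$. Thus
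\[
|u-v_i|\leq\sum\nolimits_{j\geq i}2^{j+3}r_j\quad\text{almost everywhere.}
\]

For $Q\in\Delta$, let $i(Q)$ be the least $i$ such that $Q$ meets $E_i$. The cubes with $i(Q)=i$ lie in $\{g>2^{i-1}\}$, which has finite measure. Applying Lemma~\ref{lem:Lip} on the maximal such cubes gives
\[
\sum\nolimits_Q\beta_{v_{i(Q)}}(Q)^2\mu(Q)\lesssim\sum\nolimits_i4^i\mu(\{g>2^{i-1}\})\lesssim\|g\|^2 .
\]
If $Q\in\Delta_k$ and $j\geq i(Q)$, then $2^kr_j\leq C$ on $5Q$. Minkowski's inequality in $\ell^2(\Z)$ therefore gives
\begin{align*}
\sum_Q\ell(Q)^{-2}\int_{5Q}|u-v_{i(Q)}|^2\d\mu
&\lesssim\int\sum_k\Big(\sum_j2^j\,2^kr_j\one_{\{2^kr_j\leq C\}}\Big)^2\d\mu\\
&\lesssim\int\Big(\sum_{j:\,r_j(x)>0}2^j\Big)^2\d\mu(x)\lesssim\|g\|^2,
\end{align*}
because $r_j(x)>0$ implies that $2^j<g(x)$. Adding these two estimates gives $[u]_1\lesssim\|g\|$.
\end{proof}

\subsection{Smooth Decompositions}

For each $k$, fix a smooth partition of unity $\{\eta_Q\}_{Q\in\Delta_k}$, with $\eta_Q$ supported in $2Q$ and $|D^j\eta_Q|\lesssim\ell(Q)^{-j}$ for $j\leq2$. Suppose that $u\in L^2(\mu)$ and $[u]_1<\infty$, and set
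\[
u_k\coloneqq\sum\nolimits_{Q\in\Delta_k}\eta_Qp_Q
\quad\text{ and }\quad
a_Q\coloneqq\eta_Q(u_{k+1}-u_k)\quad\text{for }Q\in\Delta_k .
\]
Then $\|u-u_k\|\lesssim2^{-k}[u]_1$. Also, $u_k\to0$ locally uniformly as $k\to-\infty$, since $\sup_{5Q}|p_Q|\lesssim\mu(Q)^{-1/2}\|u\|$. Hence
\begin{equation}\label{eq:decomp}
u=\lim_{N\to\infty}\sum_{|k|\leq N}\sum_{Q\in\Delta_k}a_Q\quad\text{ in }L^2_{\mathrm{loc}}(\mu).
\end{equation}
If $Q\in\Delta_k$, $Q'\in\Delta_k\cup\Delta_{k+1}$ and $2Q'$ meets $2Q$, then $Q'\subseteq5Q$. By \eqref{eq:aff}, we then have $\sup_{2Q}|p_{Q'}-p_Q|\lesssim\ell(Q)(\beta_u(Q)+\beta_u(Q'))$. Subtracting $p_Q$ from both $u_k$ and $u_{k+1}$, we obtain numbers $c_Q$ such that
\begin{equation}\label{eq:atoms}
|D^ja_Q|\leq\ell(Q)^{1-j}c_Q\quad(j=0,1,2)
\qquad\text{and}\qquad
\sum\nolimits_Qc_Q^2\mu(Q)\lesssim[u]_1^2 .
\end{equation}

The gradients $\nabla a_Q$ have mean zero for Lebesgue measure. The following lemma transfers this cancellation to $\mu$.

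\begin{lem}\label{lem:blocks}
Let $\{f_Q\}$ be a finite family of $\mathcal C^1$ functions, indexed by dyadic cubes, such that $f_Q$ is supported in $2Q$, $\int f_Q\d x=0$ and $|f_Q|+\ell(Q)|\nabla f_Q|\leq b_Q$ with $b_Q>0$. Set $S\coloneqq(\sum b_Q^2\one_Q)^{1/2}$. The index set can be partitioned into families $\cF$, each consisting of subcubes of a dyadic cube $R_\cF$, such that $f_\cF\coloneqq\sum_{Q\in\cF}f_Q$ satisfies
\[
\Big\|\sum\nolimits_\cF\one_{5R_\cF}\cM f_\cF\Big\|_{L^p(\mu)}\lesssim\|S\|_{L^p(\mu)},\qquad p\in\{1,2\}.
\]
\end{lem}

\begin{proof}
Let $i(Q)$ be the largest integer $i$ such that $|Q\cap\{S>2^i\}|>\frac12|Q|$. For each $i$, and each maximal cube $R$ with $i(R)=i$, form the family $\cF\coloneqq\{Q\subseteq R:i(Q)=i\}$, and write $R_\cF\coloneqq R$ and $i_\cF\coloneqq i$. For $Q\in\cF$, the set $E_Q\coloneqq Q\cap\{S\leq2^{i+1}\}$ satisfies $|E_Q|\geq\frac12|Q|$.

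Let $q\coloneqq4n$. The Littlewood--Paley estimate for smooth molecules and the Fefferman--Stein inequality (see \cite[Theorem 3.5 and Proposition 2.7]{FJ}) give
\[
\|\cM f_\cF\|_{L^q(\d x)}\lesssim\Big\|\Big(\sum_{Q\in\cF}b_Q^2\one_Q\Big)^{1/2}\Big\|_{L^q(\d x)}
\lesssim\Big\|\Big(\sum_{Q\in\cF}b_Q^2\one_{E_Q}\Big)^{1/2}\Big\|_{L^q(\d x)}\leq2^{i+1}|R|^{1/q}.
\]
Thus $(\fint_{5R}(\cM f_\cF)^4\d\mu)^{1/4}\lesssim2^i$ by \eqref{eq:avg}. For $\varphi\geq0$, H\"older's inequality gives
\[
\int\sum\nolimits_\cF\one_{5R_\cF}(\cM f_\cF)\varphi\d\mu\lesssim\int\sum\nolimits_\cF2^{i_\cF}\one_{R_\cF}\,(\cM_\mu\varphi^{4/3})^{3/4}\d\mu .
\]
Taking $\varphi=1$ when $p=1$, and using duality when $p=2$, we see that it suffices to bound $\sum2^{i_\cF}\one_{R_\cF}$ in $L^p(\mu)$. For fixed $i$, the cubes $R_\cF$ are disjoint, and $\mu(R_\cF)\lesssim\mu(R_\cF\cap\{S>2^i\})$ by \eqref{eq:avg}. Therefore
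\[
\Big\|\sum\nolimits_\cF2^{i_\cF}\one_{R_\cF}\Big\|_{L^p(\mu)}^p\lesssim\sum\nolimits_i2^{ip}\mu(\{S>2^i\})\lesssim\|S\|^p_{L^p(\mu)},
\]
as required.
\end{proof}

\begin{proof}[Proof that {$\|u^\sharp\|\lesssim[u]_1$}]
Let $U$ be any finite sum of the functions $a_Q$. Apply Lemma~\ref{lem:blocks} to $f_Q=\nabla a_Q$ with $b_Q=2c_Q$, and set $U_\cF\coloneqq\sum_{Q\in\cF}a_Q$, which is supported in $2R_\cF$. We have
\[
|U_\cF(x)-U_\cF(y)|\lesssim|x-y|(\cM f_\cF(x)+\cM f_\cF(y))
\quad\text{ and }\quad
|U_\cF|\lesssim\ell(R_\cF)\cM f_\cF .
\]
Use the first estimate when $x,y\in5R_\cF$, and the second when one of the points lies outside $5R_\cF$. This shows that a multiple of $\one_{5R_\cF}\cM f_\cF$ is a Haj{\l}asz gradient of $U_\cF$. Summing over $\cF$, Lemma~\ref{lem:blocks} and \eqref{eq:atoms} give $\|U^\sharp\|\lesssim[u]_1$. The result follows from \eqref{eq:decomp} and Fatou's lemma. This completes the proof of Proposition~\ref{prop:Dor}.
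\end{proof}

\subsection{Boundedness of the Form}

The same decomposition controls the drift.

\begin{prop}\label{prop:form}
If $u,v\in\test(\R^n)$, then $|\langle Lu,v\rangle|\lesssim\|u^\sharp\|\|v^\sharp\|$.
\end{prop}

\begin{proof}
The right-hand side is finite by Theorem~\ref{thm:powers} and Proposition~\ref{prop:Dor}. The sums in \eqref{eq:decomp} are finite for each $N$, and $L^*v$ has compact support. It therefore suffices to bound finite sums $\sum_Q\langle La_Q,v\rangle$.

Let $q_Q$ be the best affine approximation to $v$ in $L^2(5Q,\mu)$. By \eqref{eq:atoms},
\[
\sum\nolimits_Q|\langle La_Q,v-q_Q\rangle|\lesssim\sum\nolimits_Qc_Q\beta_v(Q)\mu(Q)\lesssim[u]_1[v]_1 .
\]
Since $Lq_Q=0$ and $\int L(a_Qq_Q)\d\mu=0$, the product rule \eqref{eq:product} gives
\[
\langle La_Q,q_Q\rangle=2\int\tr(Af_Q)\d\mu,\qquad f_Q\coloneqq\nabla q_Q\otimes\nabla a_Q .
\]
The vector $\nabla q_Q$ is constant, so $\int f_Q\d x=0$. By \eqref{eq:aff}, the projection onto affine functions in $L^2(5Q,\mu)$ has kernel bounded by $C/\mu(5Q)$. Applying it to $v-v_{5Q}$ shows that $|\nabla q_Q|\lesssim\inf_Qv^\sharp$. Lemma~\ref{lem:blocks} with $p=1$ now gives
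\[
\Big|\sum\nolimits_Q\langle La_Q,q_Q\rangle\Big|\lesssim\Big\|\sum\nolimits_Qf_Q\Big\|_{L^1(\mu)}\lesssim\int v^\sharp\Big(\sum\nolimits_Qc_Q^2\one_Q\Big)^{1/2}\d\mu\lesssim\|v^\sharp\|[u]_1 .
\]
The result follows from Proposition~\ref{prop:Dor}.
\end{proof}

\section{Maximal Inequalities for Singular Potentials}\label{sec:pot}

We now prove the estimate that separates $L$ from a potential, following the strategy of Auscher--Ben Ali in~\cite{AB}. In this section, $\cL$ denotes either $L$ or
\[
L^*=L-2W^{-1}\div(WA)\cdot\nabla ,
\]
and the constants may also depend on $\upsilon$.

\begin{lem}\label{lem:sub}
If $w\in W^{2,n}_{\mathrm{loc}}(\Omega)$ is non-negative with $\cL w\leq0$ in an open set $\Omega$, then $\sup_Qw\lesssim_p(\fint_{2Q}w^p\d\mu)^{1/p}$ for all $p>0$ and all cubes with $2Q\Subset\Omega$.
\end{lem}

\begin{proof}
By a covering argument and the standard self-improvement of such estimates (see \cite{IN}), it suffices to treat balls $B$ of radius $r$ and $p=2$. For $L$, this is \eqref{eq:lmp}.

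For $L^*$, fix $y\in B$ and set $k(\tau,x)\coloneqq K_\tau(x,y)$. Let $\eta(\tau,x)=\chi(\tau)\zeta(x)\geq0$ be a cut-off that equals one on $[0,\frac12r^2]\times\frac32B$ and is supported in $[0,r^2)\times2B$. Then $\iint wL(\eta k)\d\mu\d\tau\leq0$ and $\iint w\,\partial_\tau(\eta k)\d\mu\d\tau=-w(y)$. Since $(\partial_\tau+L)k=0$, it follows that
\[
w(y)\leq\iint w\,\big(2A\nabla\eta\cdot\nabla k-k(\partial_\tau+L)\eta\big)\d\mu\d\tau .
\]
By \eqref{eq:Gauss}, we have $k+r^2|Lk|\lesssim\mu(B)^{-1}$ on $(0,r^2]\times3B$ wherever $\tau\geq\frac12r^2$ or $|x-y|\geq\frac14r$. Thus \eqref{eq:Cacc} gives $\int_{2B\setminus\frac32B}|\nabla k|^2\d\mu\lesssim r^{-2}\mu(B)^{-1}$ for each $\tau\leq r^2$. The Cauchy--Schwarz inequality now shows that $w(y)^2\lesssim\fint_{2B}w^2\d\mu$.
\end{proof}

\begin{prop}\label{prop:max}
If $V\in B^2(\mu)$, then $\cL+V$ is maximal accretive on $\D(\cL)\cap\D(V)$, and $\|\cL u\|+\|Vu\|\lesssim\|(\cL+V)u\|$ on this domain.
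\end{prop}

\begin{proof}
We use two standard properties of reverse H\"older weights for the doubling measure $\mu$ (see \cite[Chapter I]{ST}). The weight $V$ satisfies the reverse H\"older inequality with some exponent $q>2$, and there is $\varepsilon>0$ such that
\[
\Big(\fint_QV\d\mu\Big)\Big(\fint_Q|u|^\varepsilon\d\mu\Big)^{1/\varepsilon}\lesssim\fint_QV|u|\d\mu .
\]

Suppose first that $V$ is bounded above and bounded away from zero, and let $T\coloneqq V(\cL+V)^{-1}$. If $f\geq0$, then $u\coloneqq(\cL+V)^{-1}f\geq0$, and the invariance of $\mu$ gives $\int Vu\d\mu=\int f\d\mu$. Hence $T$ is a contraction on $L^1(\mu)$.

Now let $f$ be real, bounded and compactly supported, with $f=0$ on $4Q$. In that cube, $\cL(u^2)=-2Vu^2-2A\nabla u\cdot\nabla u\leq0$. Lemma~\ref{lem:sub} with $p=\varepsilon/2$ then gives
\[
\Big(\fint_Q|Tf|^q\d\mu\Big)^{1/q}\lesssim\Big(\fint_{2Q}V\d\mu\Big)\sup_Q|u|\lesssim\fint_{2Q}|Tf|\d\mu .
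\]
An operator that is bounded on $L^1(\mu)$ and has this local property is bounded on $L^p(\mu)$ for $1<p<q$, by the extrapolation theorem of Shen and Auscher--Martell (see \cite[Theorem 3.14 and Section 5]{AM}). Thus $\|Tf\|\lesssim\|f\|$.

In general, we have $V\gtrsim\fint_QV\d\mu$ on a fixed proportion of each cube $Q$. This implies that $\fint_Q\min\{V,m\}\d\mu\gtrsim\min\{\fint_QV\d\mu,m\}$, so the potentials $\min\{V,m\}+\kappa$ belong to $B^2(\mu)$ uniformly in $m,\kappa>0$. The functions $u_m\coloneqq(\cL+\min\{V,m\}+\kappa)^{-1}f$ therefore satisfy
\[
\kappa\|u_m\|+\|\cL u_m\|+\|\min\{V,m\}u_m\|\lesssim\|f\| .
\]
A weak limit as $m\to\infty$ provides $u\in\D(\cL)\cap\D(V)$ with $(\cL+V+\kappa)u=f$ and $\|\cL u\|+\|Vu\|\lesssim\|f\|$. This proves maximal accretivity, and the estimate follows by letting $\kappa\to0$.
\end{proof}

\section{Invariant Measures with Degenerate Energy}\label{sec:ex}

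Here we construct invariant measures for which a fixed function can be approximated uniformly by functions of arbitrarily small energy. The construction is an iterated laminate, of the kind used in convex integration (see \cite{MS}). We work with $\sigma=WA$, for which the adjoint equation $\div\div\sigma=0$ is linear. Ellipticity is encoded by the open convex cone
\[
\cK\coloneqq\{\sigma\in\R^{n\times n}:\sigma=\sigma^T,\ \lambda_{\max}(\sigma)<30\lambda_{\min}(\sigma)\}
\]
of positive definite matrices. We write $a\odot b\coloneqq\frac12(a\otimes b+b\otimes a)$.

For a bounded open set $O$, a pair $(\Sigma,\phi)$ is called a \textit{perturbation in $O$} when $\Sigma\in\test(O)$ is symmetric matrix-valued, $\phi\in\test(O)$ is real-valued, $\div\div\Sigma=0$ and $\int\Sigma\d x=0$.

\subsection{Simple Laminates}

The following lemma splits a constant state into two.

\begin{lem}\label{lem:wave}
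Suppose that $\sigma\pm Z\in\cK$, $|\nu|=1$, $Z\nu\cdot\nu=0$ and $c\in\R$. For each bounded open set $O$ and each $\varepsilon>0$, there is a perturbation in $O$ such that
\[
\sigma+\Sigma\in\cK,\qquad|\Sigma|\leq|Z|+\varepsilon,\qquad|\phi|\leq\varepsilon,\qquad|\nabla\phi|\leq|c|+\varepsilon,
\]
and $(\Sigma,\nabla\phi)=\pm(Z,c\nu)$ on disjoint open sets $O_\pm\subset O$ with $|O_\pm|\geq(\frac12-\varepsilon)|O|$.
\end{lem}

\begin{proof}
Choose a smooth periodic function $s$ with $|s'|\leq1$, such that $s'$ takes each of the values $\pm1$ on an interval filling almost half of the period. Choose $\eta\in\test(O)$ with $0\leq\eta\leq1$ and $\eta=1$ on an open subset of almost full measure. For small $\kappa>0$, set
\[
\varphi(x)\coloneqq\kappa\,\eta(x)s(x\cdot\nu/\kappa),\qquad Z'\coloneqq Z+2\nu\odot Z\nu,
\]
and define
\[
\phi\coloneqq c\varphi,\qquad\Sigma\coloneqq(\nu\cdot\nabla\varphi)Z'-\nu\odot(Z'\nabla\varphi).
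\]
The double divergence of each of the two terms in $\Sigma$ equals $\partial_\nu\tr(Z'D^2\varphi)$, so $\div\div\Sigma=0$. Clearly $\int\Sigma\d x=0$. Since $Z\nu\cdot\nu=0$, we have $Z'\nu=2Z\nu$, and hence $Z'-\nu\odot Z'\nu=Z$. Therefore
\[
(\Sigma,\nabla\phi)=\eta\,s'(x\cdot\nu/\kappa)\,(Z,c\nu)+O(\kappa),
\]
with no error on the open set where $\eta=1$. The segment joining $\sigma\pm Z$ is a compact subset of $\cK$, so the result follows by taking $\kappa$ small.
\end{proof}

\subsection{Reduction of the Energy}

Two successive laminations halve the energy and return the matrix to a multiple of the identity wherever the gradient survives.

\begin{prop}\label{prop:halve}
Let $O$ be bounded and open, $w>0$, $\xi\in\R^n\setminus\{0\}$ and $\varepsilon,\vartheta>0$. There is a perturbation in $O$ such that $wI+\Sigma\in\cK$, $|\phi|\leq\varepsilon$ and
\[
\int_O\tfrac1n\tr(wI+\Sigma)\,|\xi+\nabla\phi|^2\d x\leq\vartheta w|\xi|^2|O| .
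\]
\end{prop}

\begin{proof}
Let $\vartheta_*\leq1$ be the infimum of the numbers $\vartheta$ for which the statement holds for all $O$, $w$, $\xi$ and $\varepsilon$. It suffices to show that $\vartheta_*\leq\frac12\vartheta_*$. By homogeneity and rotation, we may take $w=1$ and $\xi=e_1$.

First apply Lemma~\ref{lem:wave} with $\sigma=I$, $Z=\frac78(e_1\otimes e_2+e_2\otimes e_1)$, $\nu=e_2$ and $c=-1$. On the sets $O_\pm$, the matrix and the gradient become
\[
\sigma_\pm=I\pm Z\quad\text{ and }\quad\xi_\pm=e_1\mp e_2 .
\]
The eigenvalues of $\sigma_\pm$ belong to $\{\frac18,1,\frac{15}8\}$, and $\sigma_\pm\xi_\pm=\frac18\xi_\pm$.

Next, apply the lemma in $O_\pm$ with $\sigma=\sigma_\pm$, $Z=\frac18I-\sigma_\pm$, $\nu=\xi_\pm/|\xi_\pm|$ and $c=|\xi_\pm|$, noting that now $Z\nu=0$. The resulting states are
\[
(\tfrac18I,\,2\xi_\pm)\quad\text{ and }\quad(2\sigma_\pm-\tfrac18I,\,0).
\]
The second matrix has eigenvalues in $\{\frac18,\frac{15}8,\frac{29}8\}$, so both matrices belong to $\cK$.

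Suppose that the lemma was used with a small parameter $\varepsilon'$ each time. The states of the second type carry no energy. The states of the first type occupy two open sets of total measure at most $(\frac12+\varepsilon')|O|$, where the energy density is $\frac18|2\xi_\pm|^2=1$. The rest of $O$ has measure at most $4\varepsilon'|O|$, and the energy density there is bounded by a constant $C$ independent of $\varepsilon'$.

On the two sets of the first type, the matrix is a multiple of $I$ and the gradient is constant. For any $\vartheta>\vartheta_*$, a further perturbation in these sets therefore reduces their energy by the factor $\vartheta$. The sum of all the perturbations is a perturbation in $O$, and its scalar part is as small as we wish. Hence $\vartheta_*\leq(\frac12+\varepsilon')\vartheta+4C\varepsilon'$. Letting $\varepsilon'\to0$ and $\vartheta\to\vartheta_*$ completes the proof.
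\end{proof}

\section{Return to the Square Root Problem}\label{sec:con}

We conclude by proving the four theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Property (1) is Theorem~\ref{thm:powers} with $s=1$, combined with Proposition~\ref{prop:Dor}. The bound for $\nabla u$ in (2) then follows from \eqref{eq:gradsharp}. For $u,v\in\test(\R^n)$, Proposition~\ref{prop:form} and (1) give
\[
|\langle\sqrt Lu,\sqrt{L^*}v\rangle|=|\langle Lu,v\rangle|\lesssim\|\sqrt Lu\|\|\sqrt Lv\| .
\]
The space $\test(\R^n)$ is a core for $\sqrt L$, which has dense range. Thus $\|\sqrt{L^*}v\|\lesssim\|\sqrt Lv\|$, and this extends to all $v\in\D(\sqrt L)$ because $\sqrt{L^*}$ is closed. This proves (2).

Now assume \eqref{eq:PI}. By the theorem of Keith--Zhong in~\cite{KZ}, a Poincar\'e inequality holds with some exponent $p<2$ in place of $2$. Hence $u^\sharp\lesssim(\cM_\mu|\nabla u|^p)^{1/p}$ and $\|u^\sharp\|\lesssim\|\nabla u\|$ for $u\in\test(\R^n)$. With (1) and (2), this gives $\|\sqrt{L^*}u\|\lesssim\|\sqrt Lu\|\eqsim\|\nabla u\|$. Finally, \eqref{eq:energy} shows that
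\[
\lambda\|\nabla u\|^2\leq\|\sqrt Lu\|\|\sqrt{L^*}u\|\lesssim\|\nabla u\|\|\sqrt{L^*}u\|,
\]
which completes the proof of (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
The function $v(x)\coloneqq\max\{0,1-\sum_j|x_j|\}$ is affine on each of the $2^n$ open simplices where it is positive and no coordinate vanishes. Apply Proposition~\ref{prop:halve} with $w=1$ in each simplex, and then mollify the perturbed function. For each $k\in\N$, this provides a smooth field $\sigma_k$ with values in $\cK$, and a function $v_k\in\test(B_2)$, such that
\[
\div\div\sigma_k=0,\qquad\int(\sigma_k-I)\d x=0,\qquad|v_k-v|\leq\tfrac18,\qquad\int\tfrac1n\tr(\sigma_k)|\nabla v_k|^2\d x\leq\tfrac1k,
\]
and $\sigma_k=I$ outside $B_1$.

Choose $R_k\geq1$ so large that the derivatives of $\sigma_k(\cdot/R_k)/\tr\sigma_k(\cdot/R_k)$ of orders $1,\dots,k$ are bounded by one. Choose balls $B^k=B(x_k,R_k)$ whose doubles are disjoint. Define $\sigma\coloneqq\sigma_k((\cdot-x_k)/R_k)$ on $B^k$ and $\sigma\coloneqq I$ elsewhere, and set
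\[
W\coloneqq\tfrac1n\tr\sigma,\qquad A\coloneqq\sigma/W,\qquad u_k\coloneqq v_k((\cdot-x_k)/R_k).
\]
Then $A$ is smooth with bounded derivatives, and its eigenvalues lie in $(\frac1{30},30)$. Since $\div\div(WA)=0$, the function $W$ is the adjoint solution of Proposition~\ref{prop:Esc}. Also, $\mu(B^k)=|B^k|$, so
\begin{equation}\label{eq:small}
\|\nabla u_k\|^2\lesssim k^{-1}R_k^{-2}\mu(B^k).
\end{equation}

Let $\cL\in\{L,L^*\}$ and $\tau=C_1R_k^2$. The function $u_k$ is supported in $2B^k$ and bounded by $2$. If $C_1$ is a sufficiently large structural constant, then \eqref{eq:Gauss} and \eqref{eq:avg} give
\[
|e^{-\tau\cL}u_k|\lesssim\frac{\mu(2B^k)}{\mu(B(x_k,\sqrt\tau))},\quad\text{ and hence }\quad|e^{-\tau\cL}u_k|\leq\tfrac14\ \text{ on }B^k .
\]
On the other hand, $u_k\geq\frac58$ on $\frac1{4\sqrt n}B^k$. By doubling and the analyticity of the semigroup,
\[
\mu(B^k)\lesssim\|u_k-e^{-\tau\cL}u_k\|^2\lesssim R_k^2\|\sqrt{\cL}u_k\|^2 .
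\]
Together with \eqref{eq:small}, this shows that $\|\sqrt\cL u_k\|\gtrsim k^{1/2}\|\nabla u_k\|$.

The Poincar\'e inequality therefore fails, by (3) in Theorem~\ref{thm:main}. Suppose that the numerical range of $L$ lay in a sector of angle less than $\frac\pi2$. The Cauchy--Schwarz inequality for sectorial forms and (2) in Theorem~\ref{thm:main} would then give
\[
|\langle Lu,v\rangle|\leq C\|\nabla u\|\|\nabla v\|\leq C'\|\sqrt Lu\|\|\nabla v\|
\]
for all $u,v\in\test(\R^n)$. This would imply that $\|\sqrt{L^*}v\|\leq C'\|\nabla v\|$, which we have just disproved.
\end{proof}

\begin{rem}
The example violates \eqref{eq:Kato} at large scales. Dilating the coefficients and the functions $u_k$ shows that the inhomogeneous estimate $\|\sqrt Lu\|\leq C(\|\nabla u\|+\|u\|)$ cannot hold with a structural constant either.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:pot}]
By Proposition~\ref{prop:max}, both $H$ and $L^*+V$ are maximal accretive and injective. Since $L^*+V\subseteq H^*$, it follows that $H^*=L^*+V$.

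We use Kato's version of the Heinz inequality from~\cite{Kato}. It states that if $T_1$ and $T_2$ are maximal accretive, $\D(T_2)\subseteq\D(T_1)$ and $\|T_1u\|\leq C\|T_2u\|$, then $\D(\sqrt{T_2})\subseteq\D(\sqrt{T_1})$ and $\|\sqrt{T_1}u\|\lesssim C^{1/2}\|\sqrt{T_2}u\|$. Together with Proposition~\ref{prop:max}, it gives
\[
\|\sqrt Lu\|+\|V^{1/2}u\|\lesssim\|\sqrt Hu\|
\quad\text{ and }\quad
\|\sqrt{L^*}v\|+\|V^{1/2}v\|\lesssim\|\sqrt{H^*}v\|,
\]
with the corresponding inclusions of domains.

Conversely, if $u\in\D(\sqrt L)\cap\D(V^{1/2})$ and $v\in\D(H^*)$, then
\[
|\langle u,H^*v\rangle|=|\langle\sqrt Lu,\sqrt{L^*}v\rangle+\langle V^{1/2}u,V^{1/2}v\rangle|\lesssim(\|\sqrt Lu\|+\|V^{1/2}u\|)\|\sqrt{H^*}v\| .
\]
The functions $\sqrt{H^*}v$ form the space $\D(\sqrt{H^*})\cap\Ran(\sqrt{H^*})$, which is a core for $\sqrt{H^*}$. Hence $u\in\D(\sqrt H)$ and $\|\sqrt Hu\|\lesssim\|\sqrt Lu\|+\|V^{1/2}u\|$. The result now follows from Theorem~\ref{thm:main}.
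\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bvp}]
Let $f\in\Haj$ and $g\coloneqq\sqrt Lf$, so that $\|g\|\eqsim\|f^\sharp\|$ and $\partial_tU=-e^{-t\sqrt L}g$. Subordination and \eqref{eq:Gauss} give $|\partial_tU(s,y)|\lesssim\cM_\mu g(y)$. Hence $|U(s,y)-f(y)|\lesssim s\,\cM_\mu g(y)$ for almost every $y$. With $B\coloneqq B(x,4t)$, it follows that
\[
\frac1t\fint_{t/4}^{4t}\fint_B|U-f_B|\d\mu\d s\lesssim\cM_\mu\cM_\mu g(x)+f^\sharp(x).
\]
The function $U-f_B$ solves a uniformly elliptic non-divergence equation in $n+1$ variables, whose adjoint solution is $W(x)$. Applying \eqref{eq:lmp} and \eqref{eq:Cacc} to this equation gives
\[
N_*(\nabla_{t,x}U)\lesssim\cM_\mu\cM_\mu g+f^\sharp .
\]
Conversely, \eqref{eq:aff} shows that $\fint_t^{2t}\|\partial_tU(s)\|^2\d s\lesssim\|N_*(\nabla_{t,x}U)\|^2$, and the left-hand side tends to $\|g\|^2$ as $t\to0^+$. This proves (1).

For (2), choose $f_j\in\D(\sqrt L)$ with $-\sqrt Lf_j\to h$. By (1), the gradients of the corresponding solutions form a Cauchy sequence for the norm $\|N_*(\cdot)\|$. After subtracting constants, these solutions converge in $W^{1,2}_{\mathrm{loc}}(\R^{n+1}_+)$ to a solution $U$. It satisfies $\partial_tU=e^{-t\sqrt L}h$ and $\|N_*(\nabla_{t,x}U)\|\eqsim\|h\|$, as required.
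\end{proof}

\end{document}
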